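\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\Cu}{\mathcal C}
\newcommand{\Ze}{\mathcal Z}
\newcommand{\f}{\mathbf f}
\newcommand{\m}{\mathbf m}
\newcommand{\p}{\mathbf p}
\newcommand{\jj}{\mathbf j}
\newcommand{\ab}{\mathbf a}
\newcommand{\ov}{\overline}
\newcommand{\uK}{{}^{*}\!K}

\title{Limit heights and equidistribution for the zeros of power sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
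\begin{document}
\maketitle

\noindent{\bf Abstract.} Let $f_1,\dots,f_r$ be rational functions on a curve over a number field, multiplicatively independent modulo constants, and let $\Phi$ be an irreducible polynomial. By a theorem of Amoroso, Masser and Zannier, the zeros of the functions $\Phi(f_1^n,\dots,f_r^n)$ have bounded height. We show that their heights converge to an explicit limit and that their Galois orbits are equidistributed at every place. These points are in general not small, and no knowledge of the factorization is needed. For instance the heights of the solutions of $t^n+(1-t)^n=1$ tend to $0.3230\ldots$. Along the way we answer Levin's question for curves which lie in no proper coset of a torus. We also obtain an irreducibility criterion.

\noindent{\tt 2020 MSC codes: 11G50, 14G40, 11R09.}

\section{Introduction}

Let $\Cu$ be a smooth, projective, geometrically irreducible curve over a number field $K$, and let $\f=(f_1,\dots,f_r)$ be a tuple of non-zero elements of $K(\Cu)$. Given a polynomial $\Phi=\sum_{\m\in S}\theta_\m X^\m$ in $r$ variables, with non-zero coefficients $\theta_\m\in K(\Cu)$, we consider the equation
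\begin{equation}\label{eq}
\sum_{\m\in S}\theta_\m(t)\,\f(t)^{n\m}=0 .
\end{equation}
Let $\Ze$ be the set of $t\in\Cu(\Qb)$ which satisfy \eqref{eq} for some $n\ge1$ such that the left-hand side is not identically zero. The finitely many zeros and poles of the $f_i$ and $\theta_\m$ are disregarded throughout. We work under the following

\begin{assumption}\label{ass}
{\rm(1)} The functions $f_1,\dots,f_r$ are multiplicatively independent modulo constants.

{\rm(2)} The polynomial $\Phi$ is irreducible over $K(\Cu)$ and has at least two terms.
\end{assumption}

For a $g\times r$ integer matrix $A=(a_{ij})$, write $\f^A$ for the $g$-tuple of functions $\prod_jf_j^{a_{ij}}$, and put $|A|=\max|a_{ij}|$. The basic fact about $\Ze$ is the following special case of a theorem of Amoroso, Masser and Zannier, which extended work of Beukers \cite{Be}.

\begin{theorem}[\cite{AMZ}, Theorem 1.2]\label{thm:AMZ}
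Assume {\rm\ref{ass}(1)}, and let $V\subseteq\Gm^g$ be a closed subvariety defined over $K(\Cu)$. Then the points $t\in\Cu(\Qb)$ for which there is an $A$ with $\f^A\notin V$ and $\f^A(t)\in V_t$ have bounded height.
\end{theorem}

This leaves open how large the heights really are, and where the conjugates of a point of $\Ze$ lie. The distribution of \emph{all} the zeros of \eqref{eq} taken together is classical, see \cite{BKW}, \cite{So}. But a single Galois orbit might be a tiny part of this set, and even for $T^n+(1-T)^n-1$ the factorization over $\Q$ is unknown. In this paper we solve the problem for individual orbits.

For a morphism $\p=(p_0:\dots:p_N)\colon\Cu\to\PP^N$ over $K$, let $\ov H_\p$ be the pull-back of $\mathcal O(1)$ with the metrics given by the maximum norms. Its height function is the absolute logarithmic Weil height $h(\p(t))$. Let $\ov M$ be the bundle attached in this way to $(\f^\m)_{\m\in S}$. For a place $v$ of $K$ put
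\[
\mu_v=c_1(\ov M)_v/\deg M .
\]
If $v$ is infinite, this is the probability measure on $\Cu(\C)$ which is proportional to $dd^c\log\max_{\m\in S}|\f^\m|_v$ away from the zeros and poles of the $f_i$. If $v$ is finite, it is Chambert-Loir's measure \cite{CL} on the Berkovich curve over $K_v$. Our main result is

\begin{theorem}\label{thm:main}
Assume {\rm\ref{ass}}, and let $t_1,t_2,\dots$ be distinct points of $\Ze$.

{\rm(a)} For every morphism $\p\colon\Cu\to\PP^N$ over $K$,
\[
\lim_{k\to\infty}h(\p(t_k))=\frac{\ov H_\p\cdot\ov M}{\deg M}.
\]

{\rm(b)} For every place $v$ of $K$, the conjugates of $t_k$ over $K$ become equidistributed with respect to $\mu_v$.
\end{theorem}

Some comments are in order.

(i) The result is asymptotically exact, so it bounds the height from below as well as from above. The intersection number in (a) is often a simple integral, see \eqref{integral}.

(ii) No relation is assumed between the degree of $t_k$ and its exponent $n$.

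(iii) If $\Phi$ has two terms, the theorem follows from the equidistribution of small points \cite{SUZ}, \cite{Bi}, \cite{CL}, \cite{Yu}. That theory requires the $\ov M$-height to tend to $\ov M^2/(2\deg M)$. Our points tend to \emph{twice} this value, which is usually positive.

(iv) Irreducibility cannot be omitted, as one sees from $\f=(T,1-T)$ and $\Phi=(X_1-2)(X_2-2)$. For a reducible $\Phi$ one treats each factor separately.

\medskip
Let us explain the method on the equation
\begin{equation}\label{ge}
t^n+(1-t)^n=1 .
\end{equation}
A solution gives a point $(t,1,1)$ on the surface $T^nZ_1+(1-T)^nZ_2=1$, and there it \emph{is} a small point, for the height $h(Z_1)+h(Z_2)$. The variational principle of \cite{SUZ} and \cite{Yu} provides an auxiliary function on this surface which gives the desired estimates wherever it does not vanish. It may well vanish at $(t,1,1)$, and since the surface moves with $n$ we cannot appeal to Zariski density.

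However, the substitution $Y_1=T^nZ_1$, $Y_2=(1-T)^nZ_2$ turns the surface into the product of the $T$-line and the line $Y_1+Y_2=1$. The degree of the auxiliary function on the first factor is about $n$ times its degree on the second. In the height estimates, a differentiation costs $O(1)$ along the first factor and $O(n)$ along the second. So we may use a derivative of small weighted order in place of the function. If all such derivatives vanish, Faltings' Product Theorem shows that $t$ has bounded degree.

With more variables, the Product Theorem may instead put $\f(t)^n$ on an unknown subvariety of codimension two. We exclude this by projecting to many smaller tori and showing that the limit measures so obtained are incompatible. As a by-product we get

\begin{theorem}\label{thm:levin}
Assume {\rm\ref{ass}(1)}, and let $V\subset\Gm^r$ be a closed subvariety of codimension at least two, defined over $K(\Cu)$. Then there are only finitely many $t\in\Cu(\Qb)$ for which there is an integer $n$ with $\f^n\notin V$ and $\f(t)^n\in V_t$.
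\end{theorem}

When $V$ is a constant curve and $r\ge3$, this answers a question of Levin (see \cite[Notes to Chapter 1]{Za}) over $\Qb$, provided that the first curve lies in no proper coset. Bays and Habegger \cite{BH} treated two equal curves, under a condition on the points in the unit polycircle. The abelian analogue of Levin's question was recently settled by Barroero, Dill and K\"uhne \cite{BDK}, and a proof of the abelian Zilber--Pink conjecture is announced in \cite{OA}.

We shall in fact allow unequal exponents. Let $\Phi$ now have $g\le r$ variables. Call a non-zero $g\times r$ matrix $A$ \emph{$\delta$-balanced} if one of its $g\times g$ minors has absolute value at least $\delta|A|^g$. Define $\ov M_A$ and $\mu_{A,v}$ as above, from the morphism $((\f^A)^\m)_{\m\in S}$.

\begin{theorem}\label{thm:gen}
Assume {\rm\ref{ass}} and fix $\delta>0$. Let $t_1,t_2,\dots$ be distinct points such that $t_k$ is a zero of a non-zero function $\Phi(\f^{A_k})$, where $A_k$ is $\delta$-balanced. Then for every $\p$
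\[
h(\p(t_k))-\frac{\ov H_\p\cdot\ov M_{A_k}}{\deg M_{A_k}}\longrightarrow0 .
\]
Moreover, for every $v$, the difference between $\mu_{A_k,v}$ and the uniform probability measure on the conjugates of $t_k$ over $K$ tends weakly to zero.
\end{theorem}

We do not treat unbalanced exponents, and our proof, as written, gives no rate of convergence.

The use of very unequal weights on a product goes back to Vojta \cite{Vo} and Faltings \cite{Fa}. The closest works in method are \cite{BDK} and \cite{OA}. They too combine small sections, a weighted index and the Product Theorem at points of bounded height, in order to prove finiteness for \emph{unlikely} intersections in abelian varieties. Here that combination is applied to intersections of the expected dimension. The idea of reaching a contradiction from two limit measures is due to Ullmo \cite{Ul} and Zhang \cite{Zh2}.

The paper is arranged as follows. Section~\ref{sec:ex} contains examples and two corollaries. In section~\ref{sec:aux} we collect three lemmas. Section~\ref{sec:gen} proves equidistribution under a genericity hypothesis. In section~\ref{sec:levin} we show that this hypothesis is automatic and deduce Theorem~\ref{thm:levin}. Theorems~\ref{thm:main} and~\ref{thm:gen} follow in section~\ref{sec:main}, and section~\ref{sec:just} supplies the details for the examples.

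\section{Examples}\label{sec:ex}

Let $p_1,\dots,p_s\in\Z[T]$ have no common zero, maximal degree $d$, and no prime dividing all their coefficients. Suppose that $s\ge2$ and that $p_1/p_s,\dots,p_{s-1}/p_s$ are multiplicatively independent modulo constants. Fix non-zero integers $\alpha_i$ and put
\begin{equation}\label{sum}
R_n=\alpha_1p_1^n+\dots+\alpha_sp_s^n .
\end{equation}
Theorem~\ref{thm:main} applies with a linear $\Phi$. As $t$ runs through the zeros of the non-zero $R_n$, it gives
\begin{equation}\label{integral}
h(t)\longrightarrow\frac1d\int_0^1\log\max_j|p_j(e^{2\pi i\vartheta})|\,d\vartheta .
\end{equation}

For \eqref{ge} the limit is Smyth's constant $m(1+x+y)=0.3230\ldots$ (see \cite{Sm}). The measure $\mu_\infty$ lives on three arcs joining $e^{\pi i/3}$ to $e^{-\pi i/3}$, each of mass $1/3$. Up to signs and trivial factors, these $R_n$ are the Cauchy--Mirimanoff polynomials, which are conjectured to be irreducible (see \cite{He}). We do not prove that conjecture. We do find that every irreducible factor, outside a finite list, has nearly the height and the distribution of zeros which the conjecture predicts.

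For the equation
\begin{equation}\label{denz}
t^n+(1-t)^n+(1+t)^n=1
\end{equation}
a result of Denz, quoted in \cite{AMZ}, gives $e^{h(t)}\le2^{856}$. By \eqref{integral} the numbers $e^{h(t)}$ tend to $e^{2G/\pi}=1.7916\ldots$, where $G$ is Catalan's constant.

Since the coefficients $\theta_\m$ may be functions, the theorem also covers linear recurrences of polynomials with simple characteristic roots $\rho_1,\dots,\rho_s$, provided that the $\rho_i/\rho_s$ $(i<s)$ satisfy Assumption~\ref{ass}(1). One works on a curve which splits the characteristic polynomial.

The finite places have consequences of their own.

\begin{corollary}\label{cor:local}
Assume {\rm\ref{ass}}. Fix a finite place $v$ of $K$ and an integer $b$. Then there are only finitely many $t\in\Ze$ such that all the local degrees of $K(t)/K$ above $v$ are at most $b$.
\end{corollary}

\begin{corollary}\label{cor:irr}
In \eqref{sum} suppose that $\deg p_1=d$, $\deg p_2=d-1$ and $\deg p_i\le d-2$ for $i\ge3$. Let $\ell$ be a prime which divides $\alpha_1$ and the leading coefficient of $p_1$, but divides neither $\alpha_2$ nor the leading coefficient of $p_2$. Then there is a finite set of polynomials with the following property. For every $n$ prime to $\mathrm{ord}_\ell(\alpha_1)$, the polynomial $R_n$ is the product of a single polynomial irreducible over $\Q$ and of members of this set.
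\end{corollary}

The Newton polygon at $\ell$ accounts for only $n$ of the $dn$ zeros here, and equidistribution accounts for the rest. For example
\begin{equation}\label{99}
2(2T^2+99)^n+T^n+1
\end{equation}
is irreducible over $\Q$ for all large $n$.

\section{Auxiliary results}\label{sec:aux}

A sum $\sum_v$ over the places of a number field $K'$ always includes the weights $[K'_v:\Q_v]/[K':\Q]$. Intersection numbers are normalized accordingly. The height of a polynomial is the projective height of its coefficients. A variety over $K$ is integral, but need not be geometrically integral.

We use adelic line bundles as in \cite{Zh} and \cite{YZ}, with additive notation. The bundle $\ov{\mathcal O}(1)$ with the maximum norms is nef, and $\ov{\mathcal O}(1)^2=0$ on $\PP^1$. Pull-backs of nef bundles are nef, and intersection numbers of nef bundles are non-negative. A real number $\lambda$ also denotes the trivial bundle with $\|1\|=e^{-\lambda}$ at the infinite places. It is nef if $\lambda\ge0$.

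Let $\ov L_0,\dots,\ov L_e$ be differences of nef bundles on a projective variety of dimension $e$, and let $s$ be a non-zero rational section of $L_0$. By \cite{CLT},
\begin{equation}\label{ind}
\ov L_1\cdots\ov L_e\cdot\mathrm{div}(s)=\ov L_0\cdots\ov L_e+\sum_v\int\log\|s\|_v\,c_1(\ov L_1)_v\cdots c_1(\ov L_e)_v .
\end{equation}

By a \emph{test bundle} on $\Cu$ we mean $\pm\ov F$, where $\ov F$ is of one of the following types. Each has a distinguished rational section $1$, and we put $\lambda_v=-\log\|1\|_v$.

\smallskip
(T1) $\ov F=\ov H_\p$, with non-zero $p_i\in K(\Cu)$. Here $\lambda_v=\log\max_i|p_i|_v$ for all $v$.

(T2) $F$ is trivial, $\lambda_v$ is a smooth function at one infinite place, and $\lambda_v=0$ elsewhere.

(T3) $F$ is trivial, $\lambda_v=\log\max_i|p_i|_v-\log\max_j|p'_j|_v$ at one finite place, and $\lambda_v=0$ elsewhere. Here the non-zero functions $p_i$ and $p'_j$ generate the same invertible subsheaf of $K(\Cu)$.

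\smallskip
At a real place we take $\lambda_v$ in (T2) invariant under complex conjugation. This loses nothing, as all our measures are invariant. Up to rational multiples, the functions in (T3) are the model functions, which are dense among the continuous functions on the Berkovich curve (see \cite[Section 3]{Yu}). Every test bundle is a difference of nef bundles, and $h_{\ov F}(t)=\sum_v\lambda_v(t)$ for all but finitely many $t$.

\begin{lemma}\label{lem:yuan}
Let $\ov L,\ov P,\ov Q$ be nef on a projective variety of dimension $e$, and let $\varepsilon\in(0,1]$ be rational. Suppose that
\[
(e+1)\,\ov L^e(\ov P-\ov Q)>\varepsilon\,(\ov L+\ov P+\ov Q)^{e+1}.
\]
Then some positive multiple of $\ov L+\varepsilon(\ov P-\ov Q)$ has a non-zero section of norm at most $1$ at every place.
\end{lemma}

\begin{proof}
Yuan's inequality (\cite[Theorem 2.2]{Yu}, and \cite[Theorem 5.2.2]{YZ} for adelic bundles) states that $\widehat{\rm vol}(\ov L_1-\ov L_2)\ge\ov L_1^{e+1}-(e+1)\ov L_1^e\ov L_2$ for nef $\ov L_1,\ov L_2$. Take $\ov L_1=\ov L+\varepsilon\ov P$ and $\ov L_2=\varepsilon\ov Q$. On expanding, the right-hand side is at least
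\[
(e+1)\varepsilon\,\ov L^e(\ov P-\ov Q)-(e+1)\varepsilon^2(\ov L+\ov P)^e\ov Q .
\]
This is positive, because $(e+1)(\ov L+\ov P)^e\ov Q\le(\ov L+\ov P+\ov Q)^{e+1}$.
\end{proof}

\begin{lemma}\label{lem:prod}
Given $g\ge1$ and $\iota\in(0,1]$, there is $c$ with the following property. Let $P\in K[U,Y_1,\dots,Y_g]$ be non-zero, of degree at most $d_1$ in $U$ and at most $d_2$ in the $Y_j$, where $d_2\ge1$ and $d_1\ge cd_2$. Suppose that all the derivatives $\partial_U^i\partial_Y^\jj P$ with $i/d_1+|\jj|/d_2\le\iota$ vanish at a point of $\Qb^{g+1}$. Then this point is a zero of a non-zero polynomial over $K$, of degree at most $c$, which involves either $U$ alone or the $Y_j$ alone.
\end{lemma}

\begin{proof}
We apply Faltings' Product Theorem \cite{Fa} in the form given by Evertse \cite[Theorem 1 and Corollary]{Ev}. If $d_1/d_2$ is large in terms of $g$ and $\iota$, the point lies in a product $Z_1\times Z_2\ne\PP^1\times\PP^g$. The degrees of $Z_1$ and $Z_2$, and the degree over $K$ of a field of definition for them, are bounded in terms of $g$ and $\iota$. Take a form of bounded degree over that field which vanishes on a proper factor, and multiply its conjugates.
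\end{proof}

The last lemma is a familiar estimate of Eisenstein type.

\begin{lemma}\label{lem:impl}
Let $G\in K'[Y_1,\dots,Y_s]$ have degree at most $\Delta$, and let $x\in(K'^\times)^s$ satisfy $G(x)=0$ and $\partial_1G(x)\ne0$. Let $\omega(\xi_2,\dots,\xi_s)$ be the power series without constant term such that
\[
G\big(x_1(1+\omega),x_2(1+\xi_2),\dots,x_s(1+\xi_s)\big)=0 .
\]
Then there are $\rho_v\in(0,1]$, almost all equal to $1$, with
\[
\sum_v\log(1/\rho_v)\le c(s,\Delta)\,(1+h(G)+h(1:x)),
\]
such that for $0<\sigma\le1$ the series $\omega$ converges and satisfies $|\omega|_v<\sigma$ on the polydisc $\max_j|\xi_j|_v<\sigma\rho_v$.
\end{lemma}

\begin{proof}
After division by $x_1\partial_1G(x)$ the equation reads $\omega=\sum a_{i\jj}\omega^i\xi^\jj$, where each term has $i\ge2$ or $\jj\ne0$. Put $a_v=\max(1,\max|a_{i\jj}|_v)$. Then $\sum_v\log a_v$ is the height of the polynomial $G(x_1(1+\xi_1),\dots,x_s(1+\xi_s))$, which is $\ll1+h(G)+h(1:x)$.

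Let $c_v=1$ at the finite places, and let $c_v$ be large in terms of $s$ and $\Delta$ at the infinite ones. If $\sigma'<\sigma$ and $|\xi_j|_v\le\sigma'(c_va_v)^{-2}$, the right-hand side of the equation is a contraction of the disc $|\omega|_v\le\sigma'(c_va_v)^{-1}$. Its iterates converge uniformly, so we may take $\rho_v=(c_va_v)^{-2}$.
\end{proof}

\section{The generic case}\label{sec:gen}

In this section and the next we assume only \ref{ass}(1). Fix a non-constant $u\in K(\Cu)$ and a non-principal ultrafilter on the indices $k$. Limits, and the words ``almost all $k$'', refer to this ultrafilter. Let $\uK\subset{}^*\Qb$ be the ultrapowers of $K\subset\Qb$. Thus a polynomial over $\uK$ is represented by a sequence of polynomials over $K$ of bounded degree.

Consider points $t_k\in\Cu(\Qb)$ and $g\times r$ integer matrices $A_k$, and put $n_k=|A_k|$. We call the sequence $(t_k,A_k)$ \emph{admissible} if $h(u(t_k))$ is bounded, if $[K(t_k):K]$ and $n_k$ tend to infinity, and if $A_\infty=\lim A_k/n_k$ has rank $g$. In that case put
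\[
x_k=(\f^{A_k}(t_k),u(t_k))\in(\Qb^\times)^{g+1},
\]
and let $(y_1,\dots,y_g,w)$ be the corresponding point over ${}^*\Qb$. Then $w$ is transcendental over $\uK$. We call the transcendence degree of $\uK(w,y_1,\dots,y_g)$ over $\uK(w)$ the \emph{dimension} of the sequence.

Suppose that the dimension is $g-1$. Then the ideal of relations of $(y_1,\dots,y_g,w)$ over $\uK$ is generated by one irreducible polynomial $\Psi$. For almost all $k$ it is represented by an irreducible
\[
\Psi_k=\sum_\m\psi_{k,\m}Y^\m\in K[Y_1,\dots,Y_{g+1}]
\]
with support independent of $k$. Put $\gamma_k=(\f^{A_k},1)$, and let $\ov M_k$ be the bundle on $\Cu$ attached to the morphism $(\psi_{k,\m}\gamma_k^\m)_\m$.

\begin{proposition}\label{prop:gen}
For an admissible sequence of dimension $g-1$ we have $h(\Psi_k)\ll n_k$ and $n_k\ll\deg M_k\ll n_k$ for almost all $k$. For every test bundle $\ov F$,
\[
\lim\Big(h_{\ov F}(t_k)-\frac{\ov F\cdot\ov M_k}{\deg M_k}\Big)=0 .
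\]
\end{proposition}

\begin{proof}
We drop the index $k$ and put $e=g+1$. All statements hold for almost all $k$, and the constants $c$ and the implied constants do not depend on $k$.

\medskip\noindent\emph{Step 1: sizes.}
The polynomials over $K$ of degree at most $\deg\Psi$ which vanish at $x$ are the constant multiples of $\Psi$. By Galois descent, the same is true of the polynomials over $\Qb$ of that degree which vanish at all the conjugates of $x$ over $K$. So the coefficients of $\Psi$ are determined, up to a scalar, by a bounded number of these conjugates. Since $h(1:x)\ll n$, Cramer's rule gives $h(\Psi)\ll n$.

There are two exponents $\m,\m'$ of $\Psi$ which differ in their first $g$ entries. Otherwise $\Psi$ would be a monomial times a polynomial in $Y_e$, and $w$ would be algebraic over $\uK$. Because $A_\infty$ has rank $g$ and the divisors of the $f_i$ are linearly independent, we get
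\[
\deg M\ge\deg\gamma^{\m-\m'}\gg n .
\]
After multiplying all the $\gamma^\m$ by a common monomial in the $f_i$, we have at every place
\[
\max_\m|\psi_\m\gamma^\m|_v\le\max_\m|\psi_\m|_v\prod_i\max(1,|f_i|_v)^{cn}.
\]
This gives $\deg M\ll n$ and, by \eqref{ind},
\begin{equation}\label{PM}
0\le\ov P\cdot\ov M\ll n+h(\Psi)\ll n
\end{equation}
for each fixed nef $\ov P$ on $\Cu$. In particular $\lambda=\ov F\cdot\ov M/\deg M$ is bounded.

Fix $\eta>0$ and put $\ov F'=\ov F+(\eta-\lambda)$, so that $\ov F'\cdot\ov M=\eta\deg M$. We shall prove that
\begin{equation}\label{goal}
h_{\ov F'}(t)\ge-\eta ,
\end{equation}
that is, $h_{\ov F}(t)\ge\lambda-2\eta$. This suffices, as $-\ov F$ is also a test bundle.

\medskip\noindent\emph{Step 2: intersection numbers.}
On $\Cu\times(\PP^1)^e$, with coordinates $(T,Z_1,\dots,Z_e)$, let $\ov{\mathcal O}_j$ be the pull-back of $\ov{\mathcal O}(1)$ by $Z_j$, and put $\ov L=\sum_j\ov{\mathcal O}_j$. The expression
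\[
\Xi=\sum_\m\psi_\m\gamma(T)^\m Z^\m
\]
is a section of $\ov M+\sum_j(\deg_{Y_j}\Psi)\ov{\mathcal O}_j$. Its divisor $X$ contains no fibre over a point of $\Cu$. Away from the zeros and poles of the $f_i$, the substitution $Y_j=\gamma_j(T)Z_j$ identifies $X$ with the product of the curve and the hypersurface $\Psi=0$. So $X$ is a variety of dimension $e$.

We apply \eqref{ind} to $\Xi$. A top intersection number of bundles from $\Cu$ and of bundles $\ov{\mathcal O}_j$ vanishes unless two factors come from $\Cu$ and each $\ov{\mathcal O}_j$ occurs once. In that case it equals the intersection number of those two factors on $\Cu$.

For fixed $T$, the mean of $\log\|\Xi\|_v$ with respect to $\prod_jc_1(\ov{\mathcal O}_j)_v$ is the logarithm of the Mahler measure of $\Xi(T,\cdot)$ divided by its largest coefficient. At a finite place the Mahler measure is the Gauss norm, so this mean is zero. At an infinite place it is $O(1)$. Hence, for nef $\ov P$ on $\Cu$,
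\begin{equation}\label{first}
\ov L^e\cdot\ov P\cdot X=e!\;\ov P\cdot\ov M+O(\deg P).
\end{equation}
Also $\|\Xi\|_v\le1$ at the finite places and $\|\Xi\|_v\ll1$ at the infinite ones. Together with \eqref{PM} this gives
\begin{equation}\label{second}
(\ov L+n\ov P)^{e+1}\cdot X\ll n^2
\end{equation}
whenever $\ov P$ is the sum of a fixed nef bundle on $\Cu$ and a bounded non-negative constant.

\medskip\noindent\emph{Step 3: the auxiliary function.}
Write $\ov F'=\ov P-\ov Q$, with $\ov P$ and $\ov Q$ as in \eqref{second}. By \eqref{first},
\[
\ov L^e\cdot n\ov F'\cdot X=n\,(e!\,\eta\deg M+O(1))\gg n^2 .
\]
So Lemma~\ref{lem:yuan} applies on $X$ to $\ov L,n\ov P,n\ov Q$, with some $\varepsilon>0$ independent of $k$. We obtain a non-zero section of $q(\ov L+\varepsilon n\ov F')$ of norm at most $1$. The positive integer $q$ depends on $k$, and we need no bound for it.

Choose a finite set $\mathcal F\subset K(\Cu)^\times$, closed under inversion, which generates the coordinate ring of an affine open set $\Cu'\subset\Cu$. We require it to contain the $f_i$, the functions $p_i,p'_j$ which define $\ov F$, and the affine coordinates of a projective embedding of $\Cu$. Let $\mathcal Y\subset\mathbb A^e$ be the hypersurface $\Psi=0$. Our section gives a non-zero regular function $R$ on $\Cu'\times\mathcal Y$, defined over $K$, such that
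\begin{equation}\label{small}
\log|R(T,Y)|_v\le q\sum_{j=1}^e\log^+\Big|\frac{Y_j}{\gamma_j(T)}\Big|_v+\varepsilon qn\,\lambda'_v(T)
\end{equation}
at all places and all points. Here the $\lambda'_v$ are the local functions of $\ov F'$.

We may suppose that $\Psi$ involves $Y_1$. Then $\partial_1\Psi$ is not a multiple of $\Psi$, so $\partial_1\Psi(x)\ne0$. Also $t$ avoids any given finite subset of $\Cu$. Therefore
\[
\tau=\frac{u(T)}{u(t)}-1,\qquad \xi_j=\frac{Y_j}{x_j}-1\quad(2\le j\le e)
\]
are local coordinates at $(t,x)$. We expand $R=\sum\beta_{i\jj}\tau^i\xi^\jj$, with $\beta_{i\jj}\in K(t)$.

\medskip\noindent\emph{Step 4: non-vanishing.}
We claim that for each fixed $\iota\in(0,1]$ there are $i,\jj$ with
\begin{equation}\label{index}
\beta_{i\jj}\ne0,\qquad i/n+|\jj|\le\iota q .
\end{equation}
Put $U=u(T)$ and $Y'=(Y_2,\dots,Y_e)$. Let $a(Y')$ be the leading coefficient of $\Psi$ in $Y_1$. Let $b(U)$ be a fixed non-zero polynomial over $K$ such that $b\varphi$ is integral over $K[U]$ for all $\varphi\in\mathcal F$.

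Embed $\Qb$ in $\C$. Then $a$ and $aY_1$ grow at most like a bounded power of $1+|Y'|$, while $b$ and the $b\varphi$ grow at most like a fixed power of $1+|U|$. So \eqref{small} shows that, for a suitable fixed integer $c_1$, the function $R_1=a^qb^{c_1qn}R$ satisfies
\[
|R_1|\le C_k\,(1+|U|)^{cqn}(1+|Y'|)^{cq}
\]
on the complex points of $\Cu'\times\mathcal Y$. The number $C_k$ may depend on $k$.

Let $P\ne0$ be the norm of $R_1$ from $K(\Cu\times\mathcal Y)$ to $K(U,Y')$. This extension has bounded degree, so $P$ satisfies an estimate of the same shape. Hence $P$ is a polynomial, of degree at most $d_1=c_2qn$ in $U$ and at most $d_2=c_2q$ in $Y'$, for a fixed integer $c_2$. Near $(t,x)$ the quotient $P/R$ is meromorphic and bounded, hence holomorphic.

Suppose that \eqref{index} fails. Then every monomial $\tau^i\xi^\jj$ in the expansion of $P$ has $i/n+|\jj|>\iota q$, that is, $i/d_1+|\jj|/d_2>\iota/c_2$. Since $d_1/d_2=n$ tends to infinity, Lemma~\ref{lem:prod} applies. Recall that $u(t)=x_e$. In both cases of the lemma we therefore get a non-zero polynomial in $K[Y']$, of bounded degree, which vanishes at $x$. These polynomials define a relation over $\uK$ which does not involve $Y_1$, and so is not a multiple of $\Psi$. This contradiction proves the claim.

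\medskip\noindent\emph{Step 5: the product formula.}
Let $v$ run over the places of $K(t)$. Lemma~\ref{lem:impl}, applied to $\Psi$ at $x$, gives radii $\rho'_v\le1$ with
\[
\sum_v\log(1/\rho'_v)\le cn
\]
such that $Y_1$ is analytic and $|Y_1/x_1-1|_v<1$ for $\max_j|\xi_j|_v<\rho'_v$.

Next fix $\sigma\in(0,1/2)$, and apply the lemma to the irreducible equation linking each $\varphi\in\mathcal F$ to $u$. Since $t$ has bounded height, we get radii $\rho_v\le1$ with
\[
\sum_v\log(1/\rho_v)\le c(\sigma)
\]
such that $T$ is an analytic function of $\tau$ for $|\tau|_v<\rho_v$, with values in $\Cu'$. On this disc each $|\varphi(T)/\varphi(t)-1|_v$ is less than $1$ if $v$ is finite, and less than $\sigma$ if $v$ is infinite.

We estimate \eqref{small} on the product of this disc and this polydisc. Recall that $x_j=\gamma_j(t)$ for $j\le g$. At a finite place we have $|Y_j/\gamma_j(T)|_v=1$ for $j\le g$, and also $|Y_e|_v=|u(t)|_v$ and $\lambda'_v(T)=\lambda'_v(t)$. At an infinite place we have $|Y_e|_v\le2|u(t)|_v$ and
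\[
\log^+|Y_j/\gamma_j(T)|_v\le\log2+c\sigma n\qquad(j\le g).
\]
At such a place $\lambda'_v(T)-\lambda'_v(t)$ tends to zero with $\sigma$, uniformly in $k$ and $v$. This is clear for type (T1), and follows from uniform continuity for type (T2).

So we can choose $\sigma$, independently of $k$ and $\iota$, in such a way that
\[
\sum_v\log\sup|R|_v\le\varepsilon qn\big(h_{\ov F'}(t)+\eta/2\big)+cq .
\]
Take $i,\jj$ as in \eqref{index}. The product formula and Cauchy's inequality give
\[
0=\sum_v\log|\beta_{i\jj}|_v\le\varepsilon qn\big(h_{\ov F'}(t)+\eta/2\big)+cq+\iota qn\,\big(c(\sigma)+c\big).
\]
Choose $\iota$ with $\iota(c(\sigma)+c)\le\varepsilon\eta/4$, and divide by $\varepsilon qn$. Since $n$ tends to infinity, \eqref{goal} follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:levin}}\label{sec:levin}

\begin{proposition}\label{prop:dim}
An admissible sequence with $g\times r$ matrices has dimension at least $g-1$.
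\end{proposition}

\begin{proof}
Suppose that $(t_k,A_k)$ has dimension $d\le g-2$. Let $B$ be a $(d+1)\times g$ integer matrix of rank $d+1$. Then $(t_k,BA_k)$ is admissible and $n_k\ll|BA_k|\ll n_k$. Its dimension is the rank of the differentials $\sum_jb_{ij}\,dy_j/y_j$ relative to $\uK(w)$. We call $B$ \emph{good} if this dimension is $d$. The $dy_j/y_j$ span a space of dimension $d$, so $B$ is good as soon as a certain non-zero polynomial in its entries does not vanish. For good $B$ we may use Proposition~\ref{prop:gen}, with $d+1$ in place of $g$.

Fix an infinite place $v$ of $K$, and let $\Omega$ be the complement in $\Cu(\C)$ of the zeros and poles of the $f_i$. It is connected. Define
\[
\Lambda\colon\Omega\to\R^g,\qquad \Lambda=A_\infty\,(\log|f_1|_v,\dots,\log|f_r|_v)^{\mathsf T}.
\]
For a non-zero row vector $\ab\in\R^g$, the vector $\ab A_\infty$ is non-zero. The corresponding combination of the divisors of the $f_i$ is therefore non-zero, and it has degree zero. Hence
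\begin{equation}\label{unb}
\text{$\ab\Lambda$ is harmonic on $\Omega$, and unbounded both above and below.}
\end{equation}

Let $B$ be good. Normalize the polynomials $\Psi_k$ belonging to $(t_k,BA_k)$ so that one coefficient is $1$. They have coefficients in the fixed field $K$ and height $O(n_k)$, so $\log|\psi_{k,\m}|_v=O(n_k)$ for every $\m$ in the support. It follows that the potentials
\[
\frac1{\deg M_k}\log\max_\m|\psi_{k,\m}\gamma_k^\m|_v
\]
converge, locally uniformly on $\Omega$, to a function
\[
W_B=\max_{\ab\in E_B}(c_\ab+\ab\Lambda).
\]
Here the $c_\ab$ are real numbers and $E_B$ is a finite subset of the real row space of $B$. By Step 1 above, $E_B$ has at least two elements.

Apply Proposition~\ref{prop:gen} to the test functions of type (T2) with compact support in $\Omega$. It shows that $dd^cW_B$ is the limit on $\Omega$ of the uniform measures on the conjugates of $t_k$. This limit does not depend on $B$. So $W_B-W_{B'}$ is harmonic on $\Omega$ for any two good matrices $B$ and $B'$.

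Fix a good $B$. The finitely many closed sets $\{W_B=c_\ab+\ab\Lambda\}$ cover $\Omega$, so the union of their interiors is dense. By \eqref{unb} none of them is the whole of $\Omega$. Hence there are distinct $\ab_1,\ab_2\in E_B$, and non-empty open sets $\Omega_1,\Omega_2$, such that $W_B-\ab_i\Lambda$ is constant on $\Omega_i$.

Now let $B'$ be any good matrix. After shrinking $\Omega_i$ we can find $\ab'_i\in E_{B'}$ such that $W_{B'}-\ab'_i\Lambda$ is constant on $\Omega_i$. Then the harmonic function
\[
W_B-W_{B'}-(\ab_i-\ab'_i)\Lambda
\]
is constant on $\Omega_i$, and hence on $\Omega$. Comparing $i=1$ with $i=2$ and using \eqref{unb}, we find that $\ab_1-\ab_2=\ab'_1-\ab'_2$.

Thus the non-zero vector $\ab_1-\ab_2$ lies in the row space of every good $B'$. But $d+1<g$, so this fails as soon as a second non-zero polynomial in the entries of $B'$ does not vanish. There is an integer matrix at which neither polynomial vanishes, and we have a contradiction.
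\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levin}]
Suppose that there are infinitely many distinct such points $t_k$, with exponents $n(k)$. Each exponent accounts for only finitely many points, so $|n(k)|\to\infty$. The heights are bounded by Theorem~\ref{thm:AMZ}, so the degrees tend to infinity by Northcott's theorem. Thus $(t_k,n(k)I)$ is admissible, with $g=r$.

Evaluation at $(t_k)$ embeds $K(\Cu)$ in ${}^*\Qb$, with image algebraic over $K(w)$. Under this embedding $(y_1,\dots,y_r)$ is a point of $V$. So the dimension of the sequence is at most $\dim V\le r-2$, contrary to Proposition~\ref{prop:dim}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:gen}}\label{sec:main}

We have $\ov M_{nI}=n\ov M$, so Theorem~\ref{thm:main} is a special case of Theorem~\ref{thm:gen}. For the latter it is enough to show that
\begin{equation}\label{last}
\lim\Big(h_{\ov F}(t_k)-\frac{\ov F\cdot\ov M_{A_k}}{\deg M_{A_k}}\Big)=0
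\end{equation}
for every test bundle $\ov F$ and along every non-principal ultrafilter. Indeed type (T1) then gives the statement on heights, and types (T2) and (T3) give the statement on measures, by density.

As in the preceding proof, $|A_k|\to\infty$, the heights of the $t_k$ are bounded, and their degrees tend to infinity. Since the $A_k$ are $\delta$-balanced, $A_\infty$ has rank $g$. So the sequence is admissible.

Because $\Phi$ is irreducible, its norm from $K(\Cu)$ to $K(u)$ is, up to a factor in $K(u)$, a power of a polynomial $\Psi_0(X,u)$, where $\Psi_0\in K[Y_1,\dots,Y_{g+1}]$ is irreducible. As $\Phi$ divides $\Psi_0(X,u)$ over $K(\Cu)$, we have $\Psi_0(x_k)=0$ for all large $k$. So the dimension of the sequence is at most $g-1$. By Proposition~\ref{prop:dim} it equals $g-1$. The polynomial $\Psi_0$ stays irreducible over the ultrapower $\uK$, so it generates the ideal of relations. Hence Proposition~\ref{prop:gen} applies with $\Psi_k=\Psi_0$ for all $k$.

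It remains to compare $\ov M_k$ with $\ov M_{A_k}$. All the conjugates of $\Phi$ over $K(u)$ have support $S$, and Newton polytopes add under multiplication. So the Newton polytope of $\Psi_0$ in its first $g$ variables is $\kappa$ times the convex hull of $S$, for some rational $\kappa>0$. The maximum of a linear form on a finite set depends only on the convex hull of that set. Therefore
\[
\log\max_\m|\psi_\m\gamma_k^\m|_v-\kappa\log\max_{\m\in S}|(\f^{A_k})^\m|_v
\]
is bounded independently of $k$, and it vanishes outside a fixed finite set of places. Thus $\deg M_k=\kappa\deg M_{A_k}$ and $\ov F\cdot\ov M_k=\kappa\,\ov F\cdot\ov M_{A_k}+O(1)$. Since $\deg M_k\to\infty$, Proposition~\ref{prop:gen} gives \eqref{last}. \qed

\section{Justification of the examples}\label{sec:just}

For \eqref{sum} the bundle $\ov M$ is attached to $(p_1:\dots:p_s)$. Its section $1$ has divisor $d\cdot\infty$ and norm $1/\max_j|p_j|_v$. We intersect with $\ov{\mathcal O}(1)$ by means of \eqref{ind}. The point $\infty$ has height zero. A prime contributes the logarithm of the largest Gauss norm of the $p_j$, which is zero. At the infinite place we integrate over the unit circle. This gives \eqref{integral}.

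For \eqref{ge} the integrand is $\log^+|1-e^{2\pi i\vartheta}|$, and by Jensen's formula the integral is $m(1+x+y)$. The measure $\mu_\infty$ has potential $\log\max(1,|T|,|1-T|)$. So it equals $d\vartheta$ on the arc $T=e^{2\pi i\vartheta}$, $|\vartheta|\le1/6$. The rest of it consists of the images of this piece under $T\mapsto1-T$ and $T\mapsto1/(1-T)$. For \eqref{denz} the integral is
\[
\frac4\pi\int_0^{\pi/4}\log(2\cos x)\,dx=\frac{2G}\pi .
\]

\begin{proof}[Proof of Corollary~\ref{cor:local}]
The extensions of $K_v$ of degree at most $b$ generate a finite extension $L$. The image of $\Cu(L)$ in the Berkovich curve is compact. It misses the support of $\mu_v$, which is a finite set of points of type~2. So Theorem~\ref{thm:main}(b) allows only finitely many $t\in\Ze$ with all their conjugates in $\Cu(L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irr}]
Put $a=\mathrm{ord}_\ell(\alpha_1)\ge1$, and let $b\ge1$ be the order at $\ell$ of the leading coefficient of $p_1$. The coefficient of $T^{(d-1)n}$ in $R_n$ is an $\ell$-adic unit. For $1\le j\le n$ the coefficient of $T^{(d-1)n+j}$ has order at least $a+bj$, with equality for $j=n$. So the Newton polygon ends with a segment of length $n$ and slope $b+a/n$. Thus $R_n$ has exactly $n$ zeros which are not $\ell$-integral. As $a$ is prime to $n$, they are simple and conjugate over $\Q_\ell$. Hence exactly one irreducible factor of $R_n$ over $\Q$ has such a zero, and that factor is simple.

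On the disc $|T|_\ell\le\rho$, with $1\le\rho\le\ell$, the largest of the sup norms of the $p_i$ is $\rho^{d-1}$. So $\mu_\ell$ gives mass $(d-1)/d$ to the closed unit disc, and mass $1/d$ to its open complement. By Theorem~\ref{thm:main}(b), all but finitely many $t\in\Ze$ have a conjugate in this complement. The remaining irreducible factors of the $R_n$ therefore belong to a finite set.
\end{proof}

Finally, Corollary~\ref{cor:irr} applies to \eqref{99} with $\ell=2$ and $a=1$. It remains to see that a given $t$ is a zero for only finitely many $n$. If $t=0$ or $2t^2+99=0$, then $t$ is never a zero. Otherwise, by the Skolem--Mahler--Lech theorem, infinitely many such $n$ would force both $t$ and $2t^2+99$ to be roots of unity. This is impossible, since $|t|=1$ implies $|2t^2+99|\ge97$.

\end{document}
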